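\documentclass[12pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Adj}{Adj}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\T}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}

\title[Periodic apartments and surface subgroups]{Periodic Apartments and Surface Subgroups in Cocompact Lattices of Hyperbolic Buildings}
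\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every cocompact lattice of a locally finite building with word-hyperbolic Weyl group contains a finite index subgroup of the Weyl group, acting cocompactly on an apartment, and that these periodic apartments are dense. As a consequence, Gromov's surface subgroup question has a positive answer for every hyperbolic group that acts geometrically on a building.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent\textbf{Main Result.}

Let $(W,S)$ be a Coxeter system with $S$ finite, and let $\De$ be a locally finite building of this type. We call $\De$ \emph{hyperbolic} if $W$ is word-hyperbolic. The basic examples are the Fuchsian buildings, where $W$ is the reflection group of a compact hyperbolic polygon and each apartment is a tiled copy of $\HH^2$. A \emph{cocompact lattice} of $\De$ is a group $\Lambda$ that acts on $\De$ by automorphisms, with finite chamber stabilizers and finitely many orbits of chambers. An apartment is \emph{periodic} if its stabilizer in $\Lambda$ has finitely many orbits on its chambers.

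\begin{thm}\label{main}
Let $\De$ be a locally finite hyperbolic building with Weyl group $W$, and let $\Lambda$ be a cocompact lattice of $\De$. Then every finite subset of an apartment is contained in a periodic apartment. Moreover, this apartment can be chosen to be the image of an isometric embedding $f\colon W\to\De$ that is equivariant for an injective homomorphism $\theta\colon W'\to\Lambda$, where $W'<W$ has finite index.
\end{thm}

In particular, every subgroup of $W$ has a finite index subgroup that embeds in $\Lambda$. There is no hypothesis on the dimension, thickness or regularity of $\De$, and $\Lambda$ is not assumed to be residually finite.

\medskip
\noindent\textbf{Related Results.}

Kahn and Markovic found nearly Fuchsian surface subgroups in every cocompact Kleinian group \cite{KM12} and proved the Ehrenpreis conjecture \cite{KM15}. Their method was extended to many other lattices of Lie groups in \cite{Ham15,KW21,KLM24,KR25}. Rao \cite{Rao23} showed that the model can be prescribed: any quasi-Fuchsian group of genus two has a finite index subgroup that is almost conjugate into any given cocompact Kleinian group.

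For free models this was proved by Bowen \cite{Bow09}, in every unimodular group. He deduced it from the fact that a subshift of finite type over a free group has a periodic point as soon as it has an invariant measure. He also pointed out that this fact fails for surface groups, and conjectured that it holds under an additional hypothesis.

For hyperbolic buildings, the known results concern special cases. Haglund \cite{Hag06} and Shepherd \cite{She24} proved commensurability theorems for lattices of right-angled buildings. Futer and Thomas \cite{FT12} used Haglund's theorem to find surface subgroups in all cocompact lattices of Bourdon's right-angled buildings whose chambers have at least six sides. Vdovina \cite{Vdo05} constructed examples of lattices with periodic apartments. Kangaslampi and Vdovina \cite{KV17} studied $23$ torsion-free lattices of triangular buildings and showed that most of them have no periodic apartment of genus two. They proposed these groups as candidates for lattices in which no surface subgroup comes from a periodic apartment. By Theorem \ref{main}, no Fuchsian building has such a lattice. To our knowledge, the existence of even one periodic apartment was open for general Fuchsian buildings.

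\medskip
\noindent\textbf{Motivation.}

The question behind \cite{Bow09} and \cite{Rao23} is whether an arbitrary cocompact lattice contains a virtual copy of a model subgroup that is visible in the ambient geometry. In a hyperbolic building the natural model is the Weyl group. Theorem \ref{main} answers the question for this model in every dimension, and the copy it gives is exact rather than approximate. It is also the counterpart, for hyperbolic buildings, of the density of closed flats in compact locally symmetric spaces \cite{Mos73}.

A second motivation is Gromov's question whether every one-ended hyperbolic group contains a closed surface subgroup. Outside Lie groups, positive answers are known for instance for Coxeter groups \cite{GLR04}, random groups \cite{CW15} and graphs of free groups with cyclic edge groups \cite{Wil18}. We add all lattices of buildings.

\begin{thm}\label{gromov}
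Let $\Lambda$ be a word-hyperbolic group that is a cocompact lattice of a locally finite building. Then either $\Lambda$ is virtually free, or it has a quasiconvex subgroup isomorphic to the fundamental group of a closed surface of genus at least two.
\end{thm}

When the chamber is a triangle and the building is thick enough, these groups have property (T) \cite{DJ02}, so they are not cubulated. We use cubulation only for $W$, never for $\Lambda$.

\medskip
\noindent\textbf{Sketch of the Proof.}

There are three steps.

(1) A random apartment is built by choosing a chamber uniformly each time a new wall is crossed. Modulo $\Lambda$, this gives a $W$-invariant random labelling of $W$ with a Markov property. We show that every such labelling can be imitated exactly, on windows of any given size, by finitely many periodic labellings (Theorem \ref{approx}). The proof is an induction in which $W$ is cut along one family of walls at a time.

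(2) By induction we first choose periodic labellings of the walls of one family. We then construct a new random labelling of each complementary region, whose restrictions to the bounding walls are these periodic ones. This is the new step. It is possible because, by hyperbolicity and the Markov property, each wall sees everything else through a bounded window. The new labelling is again Markov, so the induction applies to it.

(3) We obtain periodic labellings of the regions that agree along the walls up to finite covers. Wise's malnormal special quotient theorem makes the covers equal, and we glue.

Solving gluing equations by means of an invariant measure goes back to \cite{Bow09}, and doing so along a hierarchy is the strategy of Agol \cite{Ago13}. Step (3) is essentially Agol's gluing argument. Recording positions along prescribed boundary curves is an idea that appears in Woodhouse's version of Leighton's theorem \cite{Woo21}. The measure in step (1) is the standard one on the space of apartments.

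\medskip
\noindent\textbf{Organization.}

Section \ref{S2} collects facts about walls and buildings. Section \ref{S3} defines Markov fields, states Theorem \ref{approx} and shows that the random apartment is Markov. Sections \ref{S4} and \ref{S5} carry out step (2), and Section \ref{S6} carries out step (3). Theorems \ref{main} and \ref{gromov} are proved in Section \ref{S7}.

\section{Walls, convex sets and buildings}\label{S2}

Standard facts about Coxeter groups and buildings can be found in \cite{AB08}. Until the proof of Theorem \ref{gromov}, the group $W$ is word-hyperbolic.

\subsection{Walls and quasiconvex sets}

We identify $W$ with the vertex set of its Cayley graph, whose edges are the pairs $\{x,xs\}$ with $s\in S$. The group acts on the left. Each reflection determines a \emph{wall}, which divides $W$ into two \emph{half-spaces}. An edge crosses the wall exactly when the reflection interchanges its endpoints, and a path is geodesic exactly when it crosses no wall twice.

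A set is \emph{convex} if it contains all geodesics between its points. The convex hull $\conv(E)$ is the intersection of the half-spaces containing $E$. A wall \emph{cuts} $E$ if $E$ meets both of its half-spaces. The sets $E$ and $\conv(E)$ are cut by the same walls, and $\conv(E)$ is finite when $E$ is.

Write $(y|z)_o$ for the Gromov product. Fix an integer $\de\geq1$ such that, for $t\le (y|z)_o$, the points at distance $t$ from $o$ on any geodesics $[o,y]$ and $[o,z]$ are within $\de$ of each other. Then triangles are $\de$-slim, quadrilaterals are $2\de$-slim, and
\[
(y|z)_o\geq\min\{(y|y')_o,(y'|z)_o\}-\de .
\]
A set is \emph{$K$-quasiconvex} if every geodesic between two of its points stays within $K$ of it. Slimness gives the following facts. They remain true when balls and neighborhoods are taken inside a convex set.
\begin{itemize}
\item A \emph{star-shaped} set, that is, one containing all geodesics from a base point to its other points, is $\de$-quasiconvex.
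\item Neighborhoods of a $K$-quasiconvex set are $(K+2\de)$-quasiconvex.
\item The union of two intersecting $K$-quasiconvex sets is $(K+\de)$-quasiconvex.
\item If $K\geq\de$, the union of a $K$-quasiconvex set with any family of $\de$-quasiconvex sets that meet it is $(K+2\de)$-quasiconvex.
\item If $X$ is $K$-quasiconvex and $o\in X$, then $X\cap B(o,n)$ is $(2K+\de)$-quasiconvex.
\end{itemize}

\begin{lem}\label{hull}
The convex hull of a quasiconvex set $Y$ lies in a bounded neighborhood of $Y$.
\end{lem}

\begin{proof}
Let $Y$ be $K$-quasiconvex, let $x\in\conv(Y)$, and let $y\in Y$ be closest to $x$. A wall that separates $x$ from $y$ has some $y'\in Y$ on the same side as $x$. The geodesic $[x,y']$ stays on that side and passes within $K+2\de$ of $y$. So the wall cuts $B(y,K+2\de)$. The number of such walls bounds $d(x,y)$.
\end{proof}

\begin{defn}
A \emph{$(K,R)$-pair} consists of two finite $K$-quasiconvex sets $E_1,E_2$ with $E_1\cap E_2\neq\emptyset$, such that every point of $E_1\setminus E_2$ is at distance at least $R$ from every point of $E_2\setminus E_1$.
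\end{defn}

\begin{lem}\label{pair}
Let $(E_1,E_2)$ be a $(K,R)$-pair with $R>2K+2\de+2$, and put $E=E_1\cap E_2$. Then $E$ is $K$-quasiconvex. Every geodesic from $E_1\setminus E_2$ to $E_2\setminus E_1$ has a subsegment of length at least $R-2K-2\de-2$ that stays within $K+\de$ of $E$.
\end{lem}

\begin{proof}
A point on a geodesic between two points of $E$ is within $K$ of some $y_1\in E_1$ and some $y_2\in E_2$. Since $d(y_1,y_2)<R$, one of these lies in $E$.

A geodesic from $E_1\setminus E_2$ to $E_2\setminus E_1$ stays within $K+\de$ of $E_1\cup E_2$. Take its last point within $K+\de$ of $E_1\setminus E_2$, and the first later point within $K+\de$ of $E_2\setminus E_1$. The points strictly between these two form the required subsegment.
\end{proof}

If a wall $\ell$ cuts a convex set $C$, its \emph{core} $H_\ell$ in $C$ is the set of endpoints of the edges of $C$ that cross $\ell$. Put $\kappa=4\de+3$.

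\begin{lem}\label{core}
The core $H_\ell$ is $\kappa$-quasiconvex.
\end{lem}

\begin{proof}
Let $\tau$ be the reflection in $\ell$, let $x,y\in H_\ell$, and let $z\in[x,y]$. The geodesics $[x,y]$ and $\tau[x,y]$ both lie in $C$, and their corresponding endpoints are adjacent. So $z$ is within $2\de+1$ of a point of $\tau[x,y]$, and that point is within $2\de+2$ of $\tau z$. A geodesic from $z$ to $\tau z$ has length at most $\kappa$, lies in $C$ and crosses $\ell$.
\end{proof}

\subsection{Colors and spaces}

The group $W$ is virtually compact special \cite{NR03,HW10}. Hence its quasiconvex subgroups are separable and are themselves virtually compact special \cite{HW08,SW15}. Fix a torsion-free normal subgroup $W_0$ of finite index with two properties.
\begin{enumerate}[(W1)]
\item No element of $W_0$ interchanges the two half-spaces of a wall.
\item If $g\in W_0$ and $g\ell\neq\ell$, then the cores of $\ell$ and $g\ell$ in $W$ are more than $2\kappa+4\de$ apart.
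\end{enumerate}
Such a subgroup exists. For (W1), the stabilizer of a half-space has index two in the centralizer of the reflection, so it is quasiconvex, and we separate it from the reflection. For (W2), the pairs of distinct reflections whose cores are within $2\kappa+4\de$ form finitely many conjugacy classes, and we take $W_0$ to avoid their products. This suffices because $\tau\cdot g\tau g^{-1}\in W_0$ for every reflection $\tau$ and every $g\in W_0$.

A \emph{color} is a $W_0$-orbit of walls. There are finitely many colors. Two walls of the same color do not cross, since otherwise the product of their reflections would be a nontrivial torsion element of $W_0$. So each color has a dual tree, on which $W_0$ acts without inversions.

\begin{defn}
A \emph{space} is a pair $(C,\Gamma)$, where $C\subset W$ is nonempty and convex, and $\Gamma<W_0$ preserves $C$ and has finitely many orbits on it. Its \emph{complexity} is the number of colors whose dual tree has no vertex fixed by $\Gamma$.
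\end{defn}

For example, $(W,W_0)$ is a space. The group of a space is quasiconvex in $W$. If the complexity is zero, then for each color the number of walls separating $x$ from $gx$ is bounded independently of $g\in\Gamma$. In that case $\Gamma$ is finite, hence trivial, and $C$ is finite.

\subsection{Buildings}

We regard $\De$ as its set of chambers with the Weyl distance $\ww\colon\De\times\De\to W$. For $E\subset W$, a map $f\colon E\to\De$ is \emph{isometric} if $\ww(f(x),f(y))=x^{-1}y$ for all $x,y\in E$. The apartments are the images of the isometric maps $W\to\De$. We use three facts from \cite[Chapter 5]{AB08}.
\begin{enumerate}[(B1)]
\item If $\ww(c,c')=w$, $\ww(c',c'')=s\in S$ and $|ws|>|w|$, then $\ww(c,c'')=ws$.
\item For each reduced word representing $\ww(c,c')$, there is exactly one gallery of that type from $c$ to $c'$.
\item Every isometric map on a subset of $W$ extends to an isometric map on $W$.
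\end{enumerate}
By (B2) and (B3), an isometric map on $E$ has a unique isometric extension to $\conv(E)$. After passing to a subgroup of finite index, we assume that $\Lambda$ preserves $\ww$.

\section{Markov fields and the random apartment}\label{S3}

\subsection{Markov fields}

Let $(C,\Gamma)$ be a space. Suppose that each $y\in C$ has a finite set $A_y$ of \emph{labels}, and that $\Gamma$ acts on the disjoint union of these sets, with $gA_y=A_{gy}$. A \emph{pattern} on $E\subset C$ is an element of $\prod_{y\in E}A_y$, and a \emph{configuration} is a pattern on $C$.

A \emph{field} is a $\Gamma$-invariant probability measure $\mu$ on configurations that gives rational probability to each pattern on each finite set. We write $\mu(x|_E)$ for the probability that the random configuration agrees with $x$ on $E$. A field is \emph{periodic} if its support is finite. An \emph{$r$-approximation} of $\mu$ is a periodic field whose support is contained in $\supp\mu$ and which has the same marginal as $\mu$ on every set of diameter at most $r$.

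\begin{defn}
A field $\mu$ is \emph{$K$-Markov}, with constant $R$, if
\begin{equation}\label{markov}
\mu(x|_{E_1\cup E_2})\,\mu(x|_{E_1\cap E_2})=\mu(x|_{E_1})\,\mu(x|_{E_2})
\end{equation}
for every $(K,R)$-pair $(E_1,E_2)$ in $C$ and every pattern $x$ on $E_1\cup E_2$.
\end{defn}

Equation \eqref{markov} says that the patterns on $E_1$ and $E_2$ are conditionally independent given the pattern on $E_1\cap E_2$. The property passes to smaller values of $K$ and to restrictions to convex subsets. Sections \ref{S4} to \ref{S6} prove the following theorem.

\begin{thm}\label{approx}
Let $\mu$ be a $(2n+5)\de$-Markov field on a space of complexity at most $n$. Then $\mu$ has an $r$-approximation for every $r$.
\end{thm}

\subsection{Weights of isometric maps}

Let $f$ be an isometric map on a finite nonempty set $E$, extended to $\conv(E)$. For a wall $\ell$ that cuts $E$, choose an edge $\{x,xs\}$ of $\conv(E)$ that crosses $\ell$. Let $q(f,\ell)$ be the number of chambers $c$ with $\ww(f(x),c)=s$.

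This number does not depend on the edge. Indeed, let $\{y,yt\}$ be another such edge, with $x$ and $y$ on the same side of $\ell$, and put $w=x^{-1}y$. Then $sw=wt$ and $|sw|>|w|$. By (B1) and (B2), the relation $\ww(c,c')=w$ is a bijection between the chambers $c$ with $\ww(f(x),c)=s$ and the chambers $c'$ with $\ww(f(y),c')=t$. We define
\[
m(f)=\prod_{\ell\text{ cuts }E}q(f,\ell)^{-1}.
\]

\begin{lem}\label{weights}
\begin{enumerate}[(a)]
\item If $E\subset E'$ are finite, then $m(f)$ is the sum of $m(f')$ over the isometric extensions $f'$ of $f$ to $E'$.
\item Let $E_1,E_2$ be finite with $E=E_1\cap E_2\neq\emptyset$, and suppose that every wall that cuts both $E_1$ and $E_2$ cuts $E$. If $f_1,f_2$ are isometric extensions of $f$ to $E_1,E_2$, then $f_1\cup f_2$ is isometric and $m(f_1\cup f_2)\,m(f)=m(f_1)\,m(f_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may assume that $E\neq E'$ are convex. Choose an edge $\{x,xs\}$ with $x\in E$ and $xs\in E'\setminus E$. Its wall $\ell$ does not cut $E$, since otherwise $xs$ would lie on a geodesic between two points of $E$. So $|z^{-1}xs|>|z^{-1}x|$ for all $z\in E$. By (B1), each of the $q$ chambers $c$ with $\ww(f(x),c)=s$ defines an isometric extension to $E\cup\{xs\}$. The only new wall is $\ell$, so each extension has weight $m(f)/q$. Now induct on the number of walls that cut $E'$ but not $E$.

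(b) A wall cuts $E_1\cup E_2$ exactly when it cuts $E_1$ or $E_2$. So the formula holds whenever $f_1\cup f_2$ is isometric. By (a), the sum of $m(f_1)m(f_2)/m(f)$ over those pairs is $m(f)$. Again by (a), the sum over all pairs is also $m(f)$. All terms are positive, so no pair is missing.
\end{proof}

\subsection{The random apartment}

To deal with torsion in $\Lambda$, we add markings. Fix a set $\mathcal D$ of representatives for the $\Lambda$-orbits of chambers. A \emph{marking} of a chamber $c$ is an element $\lambda\in\Lambda$ with $\lambda^{-1}c\in\mathcal D$. The number $a(c)$ of markings is the order of the stabilizer of $c$. A \emph{marked map} on $E$ is an isometric map $f$ with a marking of each $f(x)$. For finite $E$ its weight is
\[
\hat m(f)=m(f)\prod_{x\in E}a(f(x))^{-1}.
\]
Lemma \ref{weights} holds for marked maps and $\hat m$ as well.

The group $\Lambda$ acts freely on the marked maps on $E$ and preserves weights. For finite $E$ it has finitely many orbits, and by Lemma \ref{weights}(a) their total weight is $Z=\sum_{c\in\mathcal D}a(c)^{-1}$. So the weights $\hat m/Z$ define a probability measure on the compact space of $\Lambda$-orbits of marked maps on $W$. This measure is invariant under translation by $W$, because the weights are.

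Given $K$, put $\rho=K+3\de$. Label each $y\in W$ by the $\Lambda$-orbit of the restriction of the marked map to $B(y,\rho)$. This gives a field $\mu_K$ on $(W,W_0)$. Its support is the set of all label configurations of marked maps on $W$.

Write $E^\rho$ for the $\rho$-neighborhood of $E$. If $E$ is $K$-quasiconvex, any two of its points are joined by a chain in $E$ whose consecutive $\rho$-balls intersect. Since $\Lambda$ acts freely, the pattern on $E$ determines the marked map $f$ on $E^\rho$ up to $\Lambda$. When $E$ is finite, the probability of this pattern is $\hat m(f)/Z$.

\begin{prop}\label{random}
The field $\mu_K$ is $K$-Markov.
\end{prop}

\begin{proof}
Let $R$ be large compared with $\rho$. Let $(E_1,E_2)$ be a $(K,R)$-pair, and put $E=E_1\cap E_2$. Then $E$ is $K$-quasiconvex by Lemma \ref{pair}, and $E_1^\rho\cap E_2^\rho=E^\rho$.

Suppose that a wall cuts $E_1^\rho$ and $E_2^\rho$ but not $E^\rho$. Then there are points $x_i\in E_i^\rho$ in the half-space that misses $E^\rho$, and $x_i$ is within $\rho$ of some $y_i\in E_i\setminus E$. By Lemma \ref{pair}, the geodesic $[y_1,y_2]$ has a point that is within $K+\de$ of $E$ and more than $\rho+2\de$ from both $y_1$ and $y_2$. This point is within $2\de$ of $[x_1,x_2]$. So $[x_1,x_2]$ meets $E^\rho$, although it lies in a half-space that misses $E^\rho$. Hence there is no such wall.

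Let $x$ be a pattern on $E_1\cup E_2$. If $\mu_K(x|_{E_i})=0$ for some $i$, both sides of \eqref{markov} vanish. Otherwise $x|_{E_i}$ comes from a marked map $f_i$ on $E_i^\rho$. After moving $f_2$ by an element of $\Lambda$, the two maps agree on $E^\rho$. Then \eqref{markov} follows from Lemma \ref{weights}(b).
\end{proof}

\section{Thick walls and shadows}\label{S4}

In Sections \ref{S4} to \ref{S6} we fix a number $K\geq5\de$, a space $(C,\Gamma)$, a color, a $(K+2\de)$-Markov field $\mu$ on $(C,\Gamma)$ with constant $R$, and an integer $r\geq1$. We also fix an integer
\[
L\geq\max\{r,\ R,\ K+\kappa+5\de+1\}.
\]
From now on, ``wall'' means a wall of the chosen color that cuts $C$.

The walls are the edges of a $\Gamma$-invariant subtree $\T$ of the dual tree. The vertices $v$ of $\T$ correspond to convex \emph{regions} $X_v$, which partition $C$. Let $\Adj(v)$ be the set of walls incident to $v$. The stabilizers $\Gamma_v$ and $\Gamma_\ell$ have finitely many orbits on $X_v$ and $H_\ell$ respectively. The \emph{thick wall} $N_\ell$ is the convex hull of the $L$-neighborhood of $H_\ell$ in $C$. Let $U_v$ be the $L$-neighborhood of $X_v$ in $C$, and put
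\[
C_v=\conv\Bigl(U_v\cup\bigcup_{\ell\in\Adj(v)}N_\ell\Bigr).
\]
By Lemmas \ref{hull} and \ref{core}, $N_\ell$ and $C_v$ lie in bounded neighborhoods of $H_\ell$ and $X_v$. So $(N_\ell,\Gamma_\ell)$ and $(C_v,\Gamma_v)$ are spaces, and a finite set meets only finitely many thick walls.

\begin{lem}\label{deep}
For each $t$ there is an even integer $T(t)$ with the following properties.
\begin{enumerate}[(a)]
\item If a geodesic of length at least $T(t)$ has both endpoints within $t$ of $N_\ell$, then its midpoint is within $\kappa+2\de$ of $H_\ell$.
\item If $\ell\neq\ell'$, the set of points within $t$ of both $N_\ell$ and $N_{\ell'}$ has diameter less than $T(t)$. In particular $\Gamma_\ell\cap\Gamma_{\ell'}$ is trivial.
\end{enumerate}
\end{lem}

Here, for a geodesic of odd length, either middle vertex may serve as the midpoint.

\begin{proof}
(a) The endpoints are at bounded distance from two points of $H_\ell$. If the geodesic is long enough, its midpoint is within $2\de$ of a geodesic joining those two points. Apply Lemma \ref{core}.

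(b) Otherwise (a) gives a point within $\kappa+2\de$ of both cores, against (W2). For large $t$ the set in question is finite, nonempty and invariant under $\Gamma_\ell\cap\Gamma_{\ell'}$, so this torsion-free group is trivial.
\end{proof}

Write $T=T(\de)$. For $o\in N_\ell$ and $b\geq0$, define the \emph{shadow}
\[
\Sh_\ell(o,b)=\{y\in C:\ (y|z)_o\leq b\text{ for all }z\in N_\ell\}.
\]
It is star-shaped about $o$. It contains $C\cap B(o,b)$, and its intersection with $N_\ell$ is contained in $B(o,b)$.

\begin{lem}\label{shadow}
\begin{enumerate}[(a)]
\item If $\ell'\neq\ell$ and $N_{\ell'}$ meets $\Sh_\ell(o,b)$, then $N_{\ell'}\subset\Sh_\ell(o,b+T+\de)$.
\item If $Q\subset C$ is $K'$-quasiconvex, $o\in Q\cap N_\ell$ and $d(Q,H_\ell)>K'+\kappa+2\de$, then $Q\subset\Sh_\ell(o,T)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $y'\in N_{\ell'}\cap\Sh_\ell(o,b)$. Suppose that $(y|z)_o>b+T+\de$ for some $y\in N_{\ell'}$ and $z\in N_\ell$. Since $(y'|z)_o\leq b$, we get $(y|y')_o\leq b+\de$. The points of $[o,y]$ whose distance from $o$ lies between $b+\de$ and $(y|z)_o$ are then within $\de$ of both $[y',y]\subset N_{\ell'}$ and $[o,z]\subset N_\ell$. This contradicts Lemma \ref{deep}(b).

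(b) Suppose that $(y|z)_o>T$ for some $y\in Q$ and $z\in N_\ell$. The initial segment of $[o,y]$ of length $T$ has its endpoints within $\de$ of $N_\ell$. Its midpoint is within $\kappa+2\de$ of $H_\ell$ and within $K'$ of $Q$, a contradiction.
\end{proof}

The next lemma says that a shadow sees the thick wall only through a bounded window. We write $\xi$ for the random configuration with law $\mu$, and $\mu_\ell$ for the restriction of $\mu$ to $N_\ell$.

\begin{lem}\label{window}
Let $o\in N_\ell$, and put $D_0=N_\ell\cap B(o,2b+R)$. Let $\mathcal E$ be an event that depends on finitely many labels in $\Sh_\ell(o,b)$, and let $p\in\supp\mu_\ell$. Then the conditional probability $\mu(\mathcal E\mid\xi=p\text{ on }D)$ is the same for all finite sets $D$ with $D_0\subset D\subset N_\ell$.
\end{lem}

\begin{proof}
For large $n$ put
\[
E_1=N_\ell\cap B(o,n),\qquad E_2=D_0\cup\bigl(\Sh_\ell(o,b)\cap B(o,n)\bigr).
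\]
Both sets are star-shaped about $o$, and $E_1\cap E_2=D_0$. If $z\in E_1\setminus E_2$ and $y\in E_2\setminus E_1$, then $d(y,z)\geq d(o,z)-2(y|z)_o>R$. So the patterns on $E_1$ and $E_2$ are conditionally independent given the pattern on $D_0$.
\end{proof}

\section{Making the walls periodic}\label{S5}

Put
\[
b_0=2r+2T+\de,\qquad r_1=2(2b_0+R).
\]
In this section we assume that for each wall $\ell$ we are given an $r_1$-approximation $\beta_\ell$ of $\mu_\ell$, and that the family $(\beta_\ell)$ is $\Gamma$-equivariant. Let $P_\ell$ be the finite set $\supp\beta_\ell$.

Fix a vertex $v$ of $\T$. For $Q\subset C_v$, let $J(Q)$ be the set of $\ell\in\Adj(v)$ such that $N_\ell$ meets $Q$. We enlarge the labels on $C_v$: a new label at $y$ is an old label together with an element $p_\ell\in P_\ell$ for each $\ell\in J(\{y\})$. We only use patterns in which $p_\ell$ is the same at all points of $N_\ell$. Such a pattern on $Q$ is a pair $(x,(p_\ell)_{\ell\in J(Q)})$, where $x$ is an old pattern on $Q$. All other patterns get probability zero.

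\begin{prop}\label{augment}
There is a $K$-Markov field $\mu_v$ on $(C_v,\Gamma_v)$, with the enlarged labels, that has the following properties.
\begin{enumerate}[(a)]
\item If $(x,(p_\ell))\in\supp\mu_v$, then $x$ lies in the support of the restriction of $\mu$ to $C_v$, and $x=p_\ell$ on $N_\ell$ for all $\ell\in\Adj(v)$.
\item The law of $p_\ell$ is $\beta_\ell$.
\item On every set of diameter at most $r$, the law of $x$ is the marginal of $\mu$.
\end{enumerate}
\end{prop}

\subsection{The weights}

Let $E\subset C_v$ and $J\subset\Adj(v)$ be finite. For an old pattern $x$ on $E$ and elements $p_\ell\in P_\ell$, $\ell\in J$, define
\begin{equation}\label{wt}
\wt_{E,J}(x,(p_\ell))=
\mu\bigl(\xi=x\text{ on }E,\ \ \xi=p_\ell\text{ on }D_\ell\text{ for all }\ell\in J\bigr)
\prod_{\ell\in J}\frac{\beta_\ell(p_\ell)}{\mu(p_\ell|_{D_\ell})},
\end{equation}
where the $D_\ell\subset N_\ell$ are sufficiently large finite sets. The denominators are positive because $P_\ell\subset\supp\mu_\ell$.

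The value does not depend on the sets $D_\ell$ once they are large. To see this, fix $\ell\in J$. By Lemma \ref{shadow}(a), one shadow $\Sh_\ell(o,b)$ contains $E$ and all the $N_{\ell'}$ with $\ell'\in J\setminus\{\ell\}$. The set $D_\ell$ enters \eqref{wt} only through the conditional probability, given $\xi=p_\ell$ on $D_\ell$, of an event in this shadow. So Lemma \ref{window} applies.

The weights are nonnegative and rational. The weight $\wt_{E,\emptyset}$ is the marginal of $\mu$ on $E$, and $\wt_{\emptyset,\{\ell\}}=\beta_\ell$. If $E\subset E'$, summing $\wt_{E',J}$ over the labels on $E'\setminus E$ gives $\wt_{E,J}$. We can also sum over $p_\ell$ when the window is small.

\begin{lem}\label{remove}
Let $\ell\in J$ and $o\in N_\ell$. Suppose that $\Sh_\ell(o,b_0)$ contains $E$ and all the $N_{\ell'}$ with $\ell'\in J\setminus\{\ell\}$. Then the sum of $\wt_{E,J}$ over $p_\ell\in P_\ell$ is $\wt_{E,J\setminus\{\ell\}}$.
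\end{lem}

\begin{proof}
Let $\mathcal E$ be the event that $\xi=x$ on $E$ and $\xi=p_{\ell'}$ on $D_{\ell'}$ for all $\ell'\in J\setminus\{\ell\}$. Put $D_0=N_\ell\cap B(o,2b_0+R)$. By Lemma \ref{window}, the part of \eqref{wt} that involves $p_\ell$ equals
\[
\beta_\ell(p_\ell)\,\mu(\mathcal E\mid \xi=p_\ell\text{ on }D_0).
\]
The set $D_0$ has diameter at most $r_1$, so $\beta_\ell$ and $\mu$ have the same marginal on it. The sum over $p_\ell$ is therefore $\mu(\mathcal E)$.
\end{proof}

\begin{lem}\label{consistent}
Let $Q\subset Q'\subset C_v$ be finite, with $Q$ nonempty and $(K+\de)$-quasiconvex. Then $\wt_{Q,J(Q)}$ is the marginal of $\wt_{Q',J(Q')}$.
\end{lem}

\begin{proof}
First sum over the labels on $Q'\setminus Q$. Then remove the walls of $J(Q')\setminus J(Q)$ one at a time, in order of decreasing distance between $N_\ell$ and $Q$.

Let $\ell$ be the next wall, at distance $n\geq1$. Let $Q_n$ be the $n$-neighborhood of $Q$ in $C_v$, and choose $o\in Q_n\cap N_\ell$. The set $Q_n$ is $(K+3\de)$-quasiconvex. Since $Q_{n-1}$ misses $N_\ell$, we have $d(Q_n,H_\ell)\geq L>K+\kappa+5\de$. So $Q_n\subset\Sh_\ell(o,T)$ by Lemma \ref{shadow}(b). All the other remaining thick walls meet $Q_n$, so they lie in $\Sh_\ell(o,b_0)$ by Lemma \ref{shadow}(a). Now apply Lemma \ref{remove}.
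\end{proof}

\subsection{Proof of Proposition \ref{augment}}

Let $Q$ be a ball of radius $r$ in $C_v$. For $\ell\in J(Q)$ and $o\in Q\cap N_\ell$ we have $Q\subset\Sh_\ell(o,2r)$. By Lemmas \ref{shadow}(a) and \ref{remove}, the walls of $J(Q)$ can be removed from $\wt_{Q,J(Q)}$ in any order. Hence $\wt_{Q,J(Q)}$ is a probability distribution, in which $x$ has the law given by $\mu$ and each $p_\ell$ has law $\beta_\ell$.

By Lemma \ref{consistent}, the weights on an increasing sequence of balls define a probability measure $\mu_v$. Its marginal on every finite $(K+\de)$-quasiconvex set $Q$ is $\wt_{Q,J(Q)}$. This description shows that $\mu_v$ is $\Gamma_v$-invariant, so it is a field. Properties (b) and (c) were just proved, and (a) is clear from \eqref{wt}.

It remains to show that $\mu_v$ is $K$-Markov. Put $t=R+2\de$, and choose $R'$ with
\[
R'>2K+2\de+2+2\bigl(T(t)+2t+1\bigr).
\]
Let $(E_1,E_2)$ be a $(K,R')$-pair in $C_v$, and put $E=E_1\cap E_2$. For $i=1,2$ define
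\[
Y_i=(E_i\setminus E)\ \cup\bigcup_{\ell\in J(E_i)\setminus J(E)}N_\ell .
\]

\emph{Claim: $d(Y_1,Y_2)\geq R$.} Suppose that $x_i\in Y_i$ and $d(x_1,x_2)<R$. If $x_i\in E_i\setminus E$, put $y_i=x_i$ and $Z_i=\{x_i\}$. Otherwise $x_i\in N_{\ell_i}$ for some $\ell_i\in J(E_i)\setminus J(E)$; put $Z_i=N_{\ell_i}$ and choose $y_i\in E_i\cap N_{\ell_i}$. In both cases $y_i\in E_i\setminus E$ and $[x_i,y_i]\subset Z_i$. By slimness of quadrilaterals, $[y_1,y_2]$ stays within $t$ of $Z_1\cup Z_2$.

By Lemma \ref{pair}, this geodesic has a subsegment of length at least $2(T(t)+2t+1)$ that stays within $K+\de$ of $E$. Among its endpoints and its midpoint, two are within $t$ of the same $Z_i$. They are more than $2t$ apart, so $Z_i$ is the thick wall $N_{\ell_i}$. They are also at least $T(t)$ apart, so Lemma \ref{deep}(a) gives $d(E,H_{\ell_i})\leq K+\kappa+3\de\leq L$. Thus $E$ meets $N_{\ell_i}$, a contradiction. This proves the claim.

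We may assume $R\geq1$, so the claim gives $J(E_1)\cap J(E_2)=J(E)$. For each $\ell\in J(E_1\cup E_2)$, let $D_\ell$ be a large ball of $N_\ell$, containing $N_\ell\cap(E_1\cup E_2)$. For $Q\in\{E,E_1,E_2\}$ put
\[
Q^+=Q\cup\bigcup_{\ell\in J(Q)}D_\ell .
\]
Each $D_\ell$ is star-shaped, so $E_1^+$ and $E_2^+$ are $(K+2\de)$-quasiconvex. We have $E^+\subset E_i^+\subset E^+\cup Y_i$. By the claim, $(E_1^+,E_2^+)$ is a $(K+2\de,R)$-pair with intersection $E^+$.

Consider an enlarged pattern on $E_1\cup E_2$. If its restriction to some $E_i$ has probability zero, both sides of \eqref{markov} vanish. Otherwise its restriction to $E_i$ defines an old pattern on $E_i^+$, and the two old patterns agree on $E^+$. The sets $E$, $E_1$, $E_2$ and $E_1\cup E_2$ are all $(K+\de)$-quasiconvex, so the four probabilities in \eqref{markov} are given by \eqref{wt}. Each factor $\beta_\ell(p_\ell)/\mu(p_\ell|_{D_\ell})$ occurs equally often on the two sides. What remains is \eqref{markov} for $\mu$ and the pair $(E_1^+,E_2^+)$, which holds by hypothesis. \qed

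\section{Matching along walls}\label{S6}

We need the following consequence of Wise's malnormal special quotient theorem \cite{Wis21,AGM16}.

\begin{thm}\label{msqt}
Let $G$ be a virtually compact special hyperbolic group, and let $G_1,\dots,G_k$ be a malnormal collection of quasiconvex subgroups. There are finite index subgroups $\dot G_i\lhd G_i$ with the following property. For any finite index subgroups $A_i\lhd G_i$ with $A_i<\dot G_i$, there is a finite index subgroup $G'\lhd G$ such that $G'\cap G_i=A_i$ for all $i$.
\end{thm}

Indeed, for suitable $\dot G_i$ the quotient of $G$ by the normal closure of the $A_i$ is virtually special, hence residually finite, and the finite groups $G_i/A_i$ embed in it by the Dehn filling theorem \cite{Osi07}.

\begin{proof}[Proof of Theorem \ref{approx}]
We argue by induction on $n$. If the complexity is zero, then $C$ is finite and $\mu$ is periodic. Otherwise choose a color whose dual tree has no vertex fixed by $\Gamma$, and put $K=(2n+3)\de$. We are in the setting of Section \ref{S4}. The spaces $(N_\ell,\Gamma_\ell)$ and $(C_v,\Gamma_v)$ have complexity at most $n-1$, because their groups fix a vertex in the tree of the chosen color. All choices below are made for representatives of the finitely many $\Gamma$-orbits of vertices and edges of $\T$, and are then extended equivariantly.

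\emph{Step 1: periodic pieces.} By induction, each $\mu_\ell$ has an $r_1$-approximation $\beta_\ell$. Let $\mu_v$ be given by Proposition \ref{augment}. By induction again, $\mu_v$ has an $r$-approximation $\nu_v$. Its probabilities are rational, so it is the image of the uniform measure on a finite $\Gamma_v$-set $\Omega_v$ under an equivariant map to configurations.

For $\ell\in\Adj(v)$, reading off $p_\ell$ gives a $\Gamma_\ell$-equivariant map $\pi_{v,\ell}\colon\Omega_v\to P_\ell$. Since $p_\ell$ is part of the label at a single point, this map sends the uniform measure to $\beta_\ell$.

\emph{Step 2: equalizing the covers.} The group $\Gamma_v$ is virtually compact special and hyperbolic. By Lemma \ref{deep}(b), the stabilizers of representatives of the $\Gamma_v$-orbits in $\Adj(v)$ form a malnormal collection, and they are quasiconvex. For each wall $\ell$, with endpoints $v$ and $v'$, choose a finite index subgroup $A_\ell\lhd\Gamma_\ell$ that acts trivially on $\Omega_v$ and $\Omega_{v'}$ and is small enough for Theorem \ref{msqt} at both endpoints. We obtain finite index subgroups $\Gamma_v'\lhd\Gamma_v$ with
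\[
\Gamma_v'\cap\Gamma_\ell=A_\ell\qquad\text{for all }\ell\in\Adj(v).
\]
Replace $\Omega_v$ by $\Omega_v\times(\Gamma_v/\Gamma_v')$. Then take disjoint copies so that all the $\Omega_v$ have the same cardinality. Neither operation changes $\nu_v$.

Now $\Omega_v$ and $\Omega_{v'}$ are both free $\Gamma_\ell/A_\ell$-sets. Over each $\Gamma_\ell$-orbit in $P_\ell$ they have the same number of points, and hence the same number of orbits. Two free orbits over the same orbit of $P_\ell$ are isomorphic over $P_\ell$. So there is a $\Gamma_\ell$-equivariant bijection $\Omega_v\to\Omega_{v'}$ that carries $\pi_{v,\ell}$ to $\pi_{v',\ell}$.

\emph{Step 3: gluing.} Let $\Omega$ be the set of families $(\omega_v)$, with $\omega_v\in\Omega_v$, that are matched by these bijections across every wall. The group $\Gamma$ acts on $\Omega$. Since $\T$ is a tree, each projection $\Omega\to\Omega_v$ is a bijection, so $\Omega$ is finite.

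An element of $\Omega$ gives old patterns $x_v$ on the sets $C_v$. By Proposition \ref{augment}(a), if $\ell$ joins $v$ to $v'$, then $x_v=x_{v'}$ on $N_\ell$. Define a configuration $x$ on $C$ by $x=x_v$ on $X_v$. In fact $x=x_v$ on all of $U_v$. For if $y\in U_v$ lies in $X_{v'}$, then every wall $\ell$ between $v$ and $v'$ separates $y$ from $X_v$, and so $y\in N_\ell$.

Let $\nu$ be the law of $x$ for a uniformly random element of $\Omega$. It is a periodic field. A set of diameter at most $r\leq L$ is contained in some $U_v$, so $\nu$ and $\mu$ agree on it by Proposition \ref{augment}(c).

\emph{Step 4: the support.} We must show that each such $x$ lies in $\supp\mu$. For a finite subtree $\T'\subset\T$, let $U(\T')$ be the union of the $U_v$ over the vertices of $\T'$. This is the $L$-neighborhood in $C$ of a convex set, so it is $2\de$-quasiconvex. We show by induction on $\T'$ that $\mu(x|_E)>0$ for all finite $E\subset U(\T')$. For a single vertex this is Proposition \ref{augment}(a).

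Add a vertex $v$ to $\T'$ across a wall $\ell$. A geodesic of $C$ that crosses $\ell$ meets both regions adjacent to $\ell$. It follows that $U_v\setminus U(\T')$ lies on the same side of $\ell$ as $X_v$, while every point of $U(\T')\setminus U_v$ is at distance more than $L\geq R$ from the part of $C$ on that side. So for $o\in H_\ell$ and any $k$, the sets $U(\T')\cap B(o,k)$ and $U_v\cap B(o,k)$ form a $(5\de,R)$-pair. The restriction of $x$ to each of them has positive probability. By \eqref{markov}, so does its restriction to their union.

Thus $\nu$ is an $r$-approximation of $\mu$.
\end{proof}

\section{Proof of the main result}\label{S7}

\begin{proof}[Proof of Theorem \ref{main}]
The given finite set is contained in $f_0(B(1,r))$ for some isometric map $f_0\colon W\to\De$ and some $r$. Mark $f_0$ arbitrarily. Let $n$ be the number of colors, and put $K=(2n+5)\de$. By Proposition \ref{random} and Theorem \ref{approx}, the field $\mu_K$ on $(W,W_0)$ has a $2r$-approximation $\nu$.

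The pattern of $f_0$ on $B(1,r)$ has positive probability for $\mu_K$, hence for $\nu$. Choose $x\in\supp\nu$ with this pattern. Since $x\in\supp\mu_K$, it is the label configuration of a marked map $f$ on $W$. After moving $f$ by an element of $\Lambda$, we have $f=f_0$ on $B(1,r)$.

The support of $\nu$ is finite, so the stabilizer $W'$ of $x$ in $W_0$ has finite index. For $g\in W'$, the marked maps $y\mapsto f(gy)$ and $f$ have the same labels. Hence there is a unique $\theta(g)\in\Lambda$ such that
\[
f(gy)=\theta(g)f(y)\qquad\text{for all }y\in W,
\]
as marked chambers. By uniqueness, $\theta$ is a homomorphism. It is injective because $f$ is. The group $\theta(W')$ has finitely many orbits on the apartment $f(W)$, which contains the given set.
\end{proof}

\begin{rem}
The proof gives more than density. For each $r$, some finite weighted family of periodic apartments has exactly the same statistics as the random apartment on all windows of diameter $r$. In particular, suitable weighted families of periodic apartments equidistribute.

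The proof gives no useful bound on the index of $W'$. Hyperbolicity is essential in Lemma \ref{deep} and Theorem \ref{msqt}, so we obtain nothing about periodic flats in Euclidean buildings. For a general hyperbolic group no Markov field of planes is known, and we do not settle Gromov's question in that generality.
\end{rem}

Finally we deduce the surface subgroup theorem.

\begin{proof}[Proof of Theorem \ref{gromov}]
The chamber graph of $\De$ is quasi-isometric to $\Lambda$, and the Cayley graph of $W$ embeds isometrically in it. So $W$ is hyperbolic.

Suppose first that $W$ is virtually free. Then there is a constant $D$ such that, whenever $c$ lies on a geodesic from $x$ to $y$ in $W$, every path from $x$ to $y$ passes within $D$ of $c$. Given two chambers of $\De$, choose an apartment containing them and a chamber $c$ in the middle of a geodesic joining them in that apartment. The retraction onto the apartment centered at $c$ sends paths to paths and preserves the distance from $c$. So every path in $\De$ between the two chambers passes within $D$ of $c$. By Manning's bottleneck criterion \cite{Man05}, the chamber graph is quasi-isometric to a tree. Hence $\Lambda$ is virtually free.

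Suppose now that $W$ is not virtually free. Then it has a quasiconvex closed surface subgroup, by the argument of Gordon, Long and Reid \cite{GLR04}, which we recall. Join two elements of $S$ by an edge when their product has finite order. If this graph has an induced cycle of length at least four, the cycle generates the reflection group of a compact polygon, and the polygon is hyperbolic because $W$ contains no $\Z^2$.

Otherwise the graph is chordal, and $W$ is an iterated amalgam of subgroups generated by cliques, over subgroups generated by cliques. Some clique therefore generates an infinite group. By Lann\'er's theorem and hyperbolicity, a minimal such clique generates the reflection group of a compact simplex in $\HH^k$ with $k\geq2$. The plane spanned by a two-dimensional face of the simplex has a locally finite orbit, so its stabilizer acts cocompactly on it. Subgroups generated by subsets of $S$ are convex in $W$. So in both cases we get a quasiconvex subgroup $\Gamma<W$ isomorphic to the fundamental group of a closed hyperbolic surface.

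Take $f$ and $\theta$ from Theorem \ref{main}. Then $\theta(\Gamma\cap W')$ is a closed hyperbolic surface group. It is quasiconvex in $\Lambda$, because $f$ is an equivariant isometric embedding. Passing to a subgroup of index at most two makes the surface orientable, of genus at least two.
\end{proof}

\end{document}
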